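\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\Cl}{\mathcal C_\ell}
\newcommand{\Kl}{\mathcal K_\ell}
\newcommand{\Ht}{\widetilde H^s}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Quasianalyticity and the nonlocal Calder\'on problem]{Quasianalyticity is the threshold for uniqueness in the nonlocal Calder\'on problem}
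\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study uniformly elliptic nonlocal operators with kernels $a(x,y)|x-y|^{-n-2s}$, and their anisotropic versions, for all $n\geq1$ and $0<s<1$. We show that unique continuation and uniqueness in the Calder\'on problem hold for all coefficients $a$ in a Denjoy--Carleman class of moderate growth if and only if the class is quasianalytic. In that case, exterior measurements on one open set determine at once the order, the kernel, a bounded measurable conductivity factor and arbitrary measurable elliptic jump rates inside the domain. Every other class contains kernels arbitrarily close to that of the fractional Laplacian for which infinitely many smooth conductivities, and infinitely many smooth potentials, have the same \emph{full} exterior Dirichlet-to-Neumann map. The uniqueness proof uses no extension problem. It continues spherical means of the kernel around their branch point and propagates smallness at low frequencies. The counterexamples come from kernels whose solutions span a finite dimensional space on a ball.
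\end{abstract}

\maketitle

\section{Introduction}

Calder\'on's problem asks whether the coefficient $\gamma$ in the equation $\Div(\gamma\nabla u)=0$ can be recovered from the map that sends boundary voltages to boundary currents. For smooth coefficients in dimensions $n\geq3$ the answer is positive, whatever the background medium. This was proved for the Euclidean metric in \cite{SU87}, and for all smooth metrics in the recent preprints \cite{OAI26a,CFKU26}.

This article concerns the same question for nonlocal diffusions. Let $n\geq1$ and $0<s<1$. A \emph{jump kernel of order $s$} is a symmetric measurable function $J$ on $\R^n\times\R^n$ such that $|x-y|^{n+2s}J(x,y)$ lies between two positive constants. It is the rate at which a particle jumps from $x$ to $y$. We define the operator $L_J$ on $H^s(\R^n)$ by
\[
 \langle L_Ju,v\rangle=\cB_J(u,v)\vcentcolon=\frac12\int_{\R^{2n}}(u(x)-u(y))(v(x)-v(y))J(x,y)\,dxdy .
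\]
The kernel $K_0=C_{n,s}|x-y|^{-n-2s}$, with the usual constant $C_{n,s}$, gives $(-\Delta)^s$.

Throughout, $\Omega\subset\R^n$ is nonempty, bounded and open, and $\Omega_e\vcentcolon=\R^n\setminus\overline\Omega$. A \emph{potential} is a real $q\in L^\infty(\Omega)$ such that zero is not a Dirichlet eigenvalue of $L_J+q$ in $\Omega$. For $f\in H^s(\R^n)$ let $u^f$ solve
\[
 (L_J+q)u=0\quad\text{in}\quad\Omega,\qquad u-f\in\Ht(\Omega).
\]
The exterior Dirichlet-to-Neumann (DN) map is given by
\[
 \langle\Lambda_J^qf,g\rangle\vcentcolon=\cB_J(u^f,g)+\int_\Omega qu^fg\,dx,\qquad g\in H^s(\R^n),
\]
and we write $\Lambda_J=\Lambda_J^0$. A \emph{conductivity} is a function $\gamma\in L^\infty(\R^n)$ with a positive lower bound. Given a background kernel $K$, we denote by $\Lambda_{K,\gamma}$ the DN map of the kernel $\gamma^{1/2}(x)\gamma^{1/2}(y)K(x,y)$.

The choice $K=K_0$ is the fractional conductivity equation. Railo and Zimmermann \cite{RZ23} showed that its conductivity is not determined when sources and measurements lie in disjoint sets. If the sets overlap, no regularity of $\gamma$ is needed.

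\begin{theorem}[Uhlmann--Zimmermann \cite{UZ26}]\label{thm: UZ}
Let $W\subset\Omega_e$ be nonempty and open, and let $\gamma_1,\gamma_2$ be conductivities. If $\Lambda_{K_0,\gamma_1}f|_W=\Lambda_{K_0,\gamma_2}f|_W$ for all $f\in C_c^\infty(W)$, then $\gamma_1=\gamma_2$ a.e.\ in $\R^n$.
\end{theorem}

Like the theorem of Ghosh, Salo and Uhlmann for potentials \cite{GSU20}, this rests on the \emph{unique continuation property} (UCP): if $u\in H^s(\R^n)$ and $u=L_Ku=0$ in a nonempty open set, then $u\equiv0$. The usual proofs of the UCP use the exact form of $K_0$, or the fact that $L_{K_0}$ is a power of a differential operator. It is therefore natural to ask for which heterogeneous backgrounds $K$ these theorems remain true, and whether a smooth background can defeat even the full data.

We answer this on the Denjoy--Carleman scale. A \emph{weight} is a nondecreasing function $\ell\colon\N_0\to[1,\infty)$ with $\ell(2k)\leq C\ell(k)$. Put $M_k\vcentcolon=k!\,\ell(k)^k$, and let $\Cl(\R^d)$ consist of the smooth functions $f$ such that, for some $H>0$,
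\begin{equation}\label{eq: class}
 \norm{\partial^\alpha f}_{L^\infty(\R^d)}\leq H^{|\alpha|+1}M_{|\alpha|}\quad\text{for all }\alpha .
\end{equation}
We call $\ell$ \emph{quasianalytic} if
\begin{equation}\label{eq: DC}
 \sum_{k\geq1}\frac1{k\,\ell(k)}=\infty .
\end{equation}
The weight $\ell=1$ gives analytic functions. The weight $\log^t(k+e)$ is quasianalytic exactly when $t\leq1$, and the Gevrey weights $(k+1)^t$, $t>0$, never are.

For $0<\delta<1/2$ let $\Gamma_\delta\vcentcolon=\{z\in\CC^n\,;\,|\im z|<\delta|\re z|\}$. We write $K\in\Kl^s$ if
\[
 K(x,y)=\frac{a(x,y,x-y)}{|x-y|^{n+2s}},
\]
where, for some $\delta$, the coefficient $a\colon\R^{2n}\times\Gamma_\delta\to\CC$ has the following properties:
\begin{enumerate}[(K1)]
\item $a(\cdot,\cdot,z)\in\Cl(\R^{2n})$, with $H$ independent of $z$, and $a$ is holomorphic in $z$;
\item $a(x,y,z)=a(y,x,z)=a(x,y,tz)$ for $t\in\R\setminus\{0\}$;
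\item for real $z$, the function $a$ is real and has a positive lower bound.
\end{enumerate}
The basic case is $a=a(x,y)$. The variable $z$ allows for anisotropic kernels such as $(A(x,y)(x-y)\cdot(x-y))^{-n/2-s}$. Our main result is the following dichotomy.

\begin{theorem}\label{thm: dichotomy}
For any $n\geq1$, $0<s<1$, $\Omega$ and weight $\ell$, the following are equivalent.
\begin{enumerate}[(i)]
\item The weight $\ell$ is quasianalytic.
\item For every $K\in\Kl^s$, the operator $L_K$ has the UCP.
\item For every $K\in\Kl^s$, the map $\gamma\mapsto\Lambda_{K,\gamma}$ is injective.
\item For every $K\in\Kl^s$, the map $q\mapsto\Lambda_K^q$ is injective.
\end{enumerate}
\end{theorem}

Theorem \ref{thm: dichotomy} is an immediate consequence of the next three theorems, which say more in both directions.

\begin{theorem}\label{thm: UCP}
Let $\ell$ be quasianalytic, $K\in\Kl^s$ and $F\in\Cl(\R^n)$. Suppose that $u\in L^2(\R^n)+L^\infty(\R^n)$ vanishes in a nonempty open set $W$ and that
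\[
 \int_{\R^n}K(x,y)u(y)\,dy=F(x)\quad\text{for }x\in W .
\]
Then $u=0$ a.e.\ in $\R^n$.
\end{theorem}

\begin{theorem}\label{thm: uniqueness}
Let $\ell$ be quasianalytic and let $W,W_1,W_2\subset\Omega_e$ be nonempty and open.
\begin{enumerate}[(i)]
\item\label{item: kernels} For $j=1,2$ let $J_j$ be a jump kernel of order $s_j\in(0,1)$ such that
\[
 J_j(x,y)=\gamma_j^{1/2}(x)\gamma_j^{1/2}(y)K_j(x,y)\quad\text{for a.e. }(x,y)\notin\Omega\times\Omega,
\]
where $\gamma_j$ is a conductivity and $K_j\in\Kl^{s_j}$. If $\Lambda_{J_1}f|_W=\Lambda_{J_2}f|_W$ for all $f\in C_c^\infty(W)$, then $s_1=s_2$ and $J_1=J_2$ a.e.\ in $\R^{2n}$. In particular, $\gamma_1=\gamma_2$ a.e.\ if $K_1=K_2$.
\item\label{item: potentials} Let $K\in\Kl^s$ and let $q_1,q_2$ be potentials. If $\Lambda_K^{q_1}f|_{W_2}=\Lambda_K^{q_2}f|_{W_2}$ for all $f\in C_c^\infty(W_1)$, then $q_1=q_2$.
\end{enumerate}
\end{theorem}

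\begin{theorem}\label{thm: counterexample}
Suppose that $\ell$ is not quasianalytic. There is $H>0$ such that for every small $\epsilon>0$ there is a kernel $K=a(x,y)|x-y|^{-n-2s}\in\Kl^s$ with
\begin{equation}\label{eq: small}
 \norm{\partial^\alpha(a-C_{n,s})}_{L^\infty(\R^{2n})}\leq\epsilon H^{|\alpha|}M_{|\alpha|}\quad\text{for all }\alpha,
\end{equation}
which equals $K_0$ near the diagonal and on $\Omega_e\times\Omega_e$ and has the following properties.
\begin{enumerate}[(i)]
\item\label{item: finite} There is a ball $D\subset\Omega$ such that the solutions $u\in H^s(\R^n)$ of $L_Ku=0$ in $\Omega$, restricted to $D$, form a finite dimensional space.
\item\label{item: noUCP} There is a nonzero $m\in C_c^\infty(\Omega)$ with $L_Km\in C_c^\infty(\Omega)$.
\item\label{item: families} For every $k\in\N$ there is a smooth $k$-parameter family of distinct conductivities $\gamma\in1+C_c^\infty(\Omega)$ with the same full DN map $\Lambda_{K,\gamma}$. There is also such a family of nonnegative potentials $q\in C_c^\infty(\Omega)$ with the same full DN map $\Lambda_K^q$.
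\end{enumerate}
\end{theorem}

\begin{remark}
The counterexamples of \cite{RZ23} disappear as soon as the two measurement sets meet. Those of Theorem \ref{thm: counterexample} survive all exterior measurements. Thus Theorem \ref{thm: UZ}, the uniqueness theorem of \cite{GSU20} and the density theorem of \cite{DSV17} can all be destroyed by a $C^\infty$-small change of the kernel. For the local equation with $n\geq3$, no smooth background has this effect on the recovery of smooth potentials \cite[Corollary 1.2]{CFKU26}.
\end{remark}

\begin{remark}
The threshold concerns the dependence of the kernel on position. We always assume analyticity in the direction of the jump, a constant order, and bounds that are uniform on $\R^{2n}$. The kernels in Theorem \ref{thm: counterexample} are specially built, and we do not claim that every kernel outside the quasianalytic classes leads to nonuniqueness.
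\end{remark}

We next compare these results with earlier work. Section \ref{sec: preliminaries} collects notation and standard tools. Theorem \ref{thm: UCP} is proved in Section \ref{sec: UCP} and Theorem \ref{thm: uniqueness} in Section \ref{sec: uniqueness}. Section \ref{sec: invariance} shows that property \ref{item: finite} of Theorem \ref{thm: counterexample} leads to invariance of the data, and Section \ref{sec: counterexamples} constructs the kernels.

\subsection{On the earlier literature}

\subsubsection{Unique continuation for nonlocal operators}
The UCP, also called antilocality, goes back to Riesz \cite{Rie38} and to Segal and Goodman \cite{SG65}. Proofs through the Caffarelli--Silvestre extension \cite{Rul15,GSU20,GLX17} apply to powers of second order operators. The closest predecessor of Theorem \ref{thm: UCP} is the theorem of Liess \cite{Lie82} on complex powers of elliptic differential operators with analytic coefficients, which uses analytic pseudodifferential calculus. The principle that branching causes antilocality is classical, and Lemma \ref{lem: branch} is a quantitative form of it. For translation invariant operators, see the criterion of Berger and Schilling \cite{BS26} and the work \cite{CGR22} on kernels supported in cones. We know of no earlier UCP for general quasianalytic kernels.

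\subsubsection{Fractional Calder\'on problems for variable kernels}
The inverse fractional conductivity problem and its Liouville transformation are due to Covi \cite{Cov20}. Global uniqueness was obtained under successively weaker assumptions in \cite{RZ23b,CRZ22,RZ24,UZ26}, always with the background $K_0$. From \cite{RZ24,UZ26} we take the idea of comparing the weighted solutions $\gamma^{1/2}u$ and then applying the UCP a second time to $\gamma_1^{1/2}-\gamma_2^{1/2}$. The passage from the UCP to Runge approximation is that of \cite{GSU20}. It was used to recover interior nonlocal terms in \cite{BGU21}. Diagonal values of a variable kernel are determined in \cite{KLZ22}, and translation invariant stable kernels in \cite{Lin26}. Theorem \ref{thm: uniqueness} contains Theorem \ref{thm: UZ} and the uniqueness theorem of \cite{GSU20} as special cases with $K=K_0$.

\subsubsection{Nonuniqueness and regularity thresholds}
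For the local problem, full data counterexamples with bounded measurable scalar conductivities are given in the preprint \cite{OAI26b}. Regularity thresholds and quasianalyticity in local anisotropic problems are studied in \cite{DEHKN26,CJLT26}. None of these results is used below.

\section{Preliminaries}\label{sec: preliminaries}

\subsection{Function spaces}
The space $\Ht(U)$ is the closure of $C_c^\infty(U)$ in $H^s(\R^n)$, and its elements vanish a.e.\ outside $U$. If $U$ is bounded, then $\cB_J$ is coercive on it by the fractional Poincar\'e inequality. We write $\norm{\cdot}_*$ for the norm of $L^2(\R^n)+L^\infty(\R^n)$, $B_r$ for the real ball $B_r(0)$, and $\langle y\rangle=(1+|y|^2)^{1/2}$. For $z\in\Gamma_\delta$ we put $[z]=(z\cdot z)^{1/2}$. This is the holomorphic extension of the real norm, and $|[z]|$ is comparable to $|z|$.

A weight grows at most polynomially, and $M_{k+1}\leq C^{k+1}M_k$. Hence $\Cl$ is an algebra closed under differentiation. The bounds \eqref{eq: class} are also preserved by composition, on either side, with uniformly analytic maps. Indeed, to compute derivatives of order $k$ at $x$ we may replace $f$ by its Taylor polynomial of degree $k$. This polynomial stays close to $f(x)$ on a complex ball of radius comparable to $1/\ell(k)$, and Cauchy's estimates apply.

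We use the Denjoy--Carleman theorem in the following form \cite[Theorems 1.3.8 and 1.4.2]{Hor}. If \eqref{eq: DC} holds, a function in $\Cl(\R^d)$ that vanishes on a nonempty open set is zero. If \eqref{eq: DC} fails, then for each compact subset $E$ of an open set $U$ there is $\chi\in\Cl\cap C_c^\infty(U)$ with $0\leq\chi\leq1$ and $\chi=1$ on $E$.

\subsection{Four standard tools}
First, for $E\subset U$ as above and every $m\geq1$ there is $\chi\in C_c^\infty(U)$ with $0\leq\chi\leq1$, $\chi=1$ on $E$ and
\begin{equation}\label{eq: cutoff}
 |\partial^\alpha\chi|\leq(C_0m)^{|\alpha|}\quad\text{for }|\alpha|\leq m+1,
\end{equation}
where $C_0$ is independent of $m$ \cite[Theorem 1.4.2]{Hor}. We call $\chi$ a \emph{cutoff of order $m$}.

Second, fix a real radial $\psi\in C_c^\infty(B_1)$ with $\psi=1$ on $B_{1/2}$, and let $S_\lambda$ be the Fourier multiplier with symbol $\psi(\xi/\lambda)$. Jackson's inequality states that
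\begin{equation}\label{eq: Jackson}
 \norm{f-S_\lambda f}_{L^p}\leq(C/\lambda)^k\max_{|\alpha|=k}\norm{\partial^\alpha f}_{L^p},\qquad k\geq1,\quad1\leq p\leq\infty .
\end{equation}
To see that $C$ is independent of $k$, apply the reverse Bernstein inequality $k$ times to each dyadic piece of $f-S_\lambda f$.

Third, let $U\subset\CC$ be a domain, $I\subset U$ a compact segment and $E\subset U$ a compact set. The two constants theorem gives $\theta\in(0,1)$ such that every bounded holomorphic function $h$ on $U$ satisfies
\begin{equation}\label{eq: two constants}
 \sup_E|h|\leq\big(\sup_I|h|\big)^\theta\big(\sup_U|h|\big)^{1-\theta}.
\end{equation}

Fourth, let $\Psi$ be holomorphic for $\re\zeta$ in an interval $I$ and $0<|\im\zeta|\leq\eta$, with $|\Psi(\zeta)|\leq C|\im\zeta|^{-3}$. Then the boundary values $\Psi(\cdot\pm i0)$ exist as distributions. For $\chi\in C_c^\infty(I)$ and $m\geq3$ they are given by
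\begin{equation}\label{eq: boundary}
\begin{split}
 \langle\Psi(\cdot\pm i0),\chi\rangle={}&\int\Psi(r\pm i\eta)\sum_{j\leq m}\chi^{(j)}(r)\frac{(\pm i\eta)^j}{j!}\,dr\\
 &+\frac{(\pm i\eta)^{m+1}}{m!}\int_0^1\!\!\int\Psi(r\pm it\eta)\chi^{(m+1)}(r)\,t^m\,drdt ;
\end{split}
\end{equation}
see \cite[Theorem 3.1.11]{Hor} and its proof.

\subsection{The finite part operator}
For $K\in\Kl^s$ we set
\[
 Pu(x)\vcentcolon=\int_{\R^n}\frac{a(x,x+z,z)u(x+z)+a(x,x-z,z)u(x-z)-2a(x,x,z)u(x)}{2|z|^{n+2s}}\,dz .
\]
Then $V\vcentcolon=P1$ is bounded and $P=V-L_K$. In particular $P$ is symmetric and extends to $H^s(\R^n)$. If $u$ vanishes near $x$, then $Pu(x)=\int K(x,y)u(y)\,dy$. Splitting the integral at $|z|=\rho\leq1$ gives
\begin{equation}\label{eq: P bound}
 |Pu(x)|\leq C\sup_{z\in\R^n\setminus\{0\}}\norm{a(\cdot,\cdot,z)}_{C^2}\Big(\rho^{2-2s}\norm u_{C^2(B_\rho(x))}+\rho^{-n-2}\norm u_*\Big).
\end{equation}
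Here $u(x)$ is estimated by comparison with its mean over $B_\rho(x)$. The bound does not use (K3), so it also applies to differences of coefficients.

\section{Unique continuation}\label{sec: UCP}

We first treat kernels that are analytic at unit scale. We show that if $u$ and $Pu-F$ are exponentially small in a ball, then the same holds in a larger ball once the high frequencies of $u$ are removed. We then iterate this step over many scales. The iteration is modelled on Bang's proof of the Denjoy--Carleman theorem \cite{Ban53}. Propagating only the low frequencies is an idea from quantitative Holmgren type theorems; see \cite{LL19}.

Let $\Sigma\vcentcolon=\{x\in\CC^n\,;\,|\im x|<1\}$. In Sections \ref{sec: regularity}--\ref{sec: step} we assume that $a$ satisfies (K2) and that
\begin{equation}\label{eq: analytic}
\begin{gathered}
 a\text{ is holomorphic with }|a|\leq A\text{ on }\Sigma\times\Sigma\times\Gamma_\delta,\\
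 a\geq1/A\text{ at real points}.
\end{gathered}
\end{equation}
Constants and ``fixed'' neighborhoods there depend only on $n,s,\delta,A$. We let $N$ be a large integer. A quantity is \emph{moderate} if it is bounded by $CN^C$, and \emph{negligible} if it is bounded by $Ce^{-\theta N}$, for some such constants $C,\theta>0$. By \eqref{eq: P bound} with $\rho$ exponentially small, $Pu(x)$ is negligible whenever $\norm u_*$ is negligible and the $C^2$ norm of $u$ in a fixed ball around $x$ is moderate.

\subsection{Analytic regularity}\label{sec: regularity}
The function $V$ is holomorphic and bounded for $|\im x|<1/2$. On $\Ht(B_r)$ we have $\cB_K(v,v)\geq C^{-1}r^{-2s}\norm v_{L^2}^2$. We may therefore fix $r_0\in(0,1/10)$ so that the form
\[
 \mathcal Q(v,\phi)\vcentcolon=-\langle Pv,\phi\rangle=\cB_K(v,\phi)-\int Vv\phi\,dx
\]
is coercive on $\Ht(B_{3r_0})$. Let $Gf\in\Ht(B_{3r_0})$ solve $PGf=f$ in $B_{3r_0}$. The operator $G$ is bounded from $L^2(B_{3r_0})$ to $H^s(\R^n)$ and symmetric on $L^2(B_{3r_0})$.

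\begin{lemma}\label{lem: regularity}
Let $U=B_{2\rho}(x_0)\subset B_{3r_0}$ and $v=u+w$, where $\norm u_{C^2(\R^n)}\leq1$ and $\norm w_{H^s(\R^n)}\leq1$. Suppose that $Pv=F$ in $U$, where $F$ is holomorphic with $|F|\leq1$ on $\Sigma$. Then $v$ extends holomorphically to a complex ball around $x_0$. The radius of the ball and a bound for the extension depend only on $\rho,n,s,\delta,A$.
\end{lemma}

\begin{proof}
If $\chi_0\in C_c^\infty(\R^n)$ equals one on $B_1$, then $P((1-\chi_0)u)$ is holomorphic and bounded in a fixed complex neighborhood of $\overline B_{3r_0}$. We may thus assume that $\norm v_{H^s}\leq C$ and that $F$ is holomorphic and bounded in such a neighborhood.

We use the parameter trick of \cite{Ang90,EPS03}. Take a real $\chi\in C_c^\infty(U)$ equal to one on $B_\rho(x_0)$, and put $\Theta_\mu(x)=x+\chi(x)\mu$ and $j_\mu=1+\mu\cdot\nabla\chi$. For small real $\mu$, a change of variables shows that $v_\mu=v\circ\Theta_\mu$ solves
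\begin{equation}\label{eq: parameter}
 v_\mu-v\in\Ht(U),\qquad\mathcal Q_\mu(v_\mu,\phi)=-\int(F\circ\Theta_\mu)j_\mu\phi\,dx\quad\text{for }\phi\in\Ht(U).
\end{equation}
Here $\mathcal Q_\mu$ is obtained from $\mathcal Q$ by replacing $K$ with $K(\Theta_\mu x,\Theta_\mu y)j_\mu(x)j_\mu(y)$ and $V$ with $(V\circ\Theta_\mu)j_\mu$. Since
\[
 |\Theta_\mu x-\Theta_\mu y-(x-y)|\leq C|\mu||x-y|,
\]
the new kernel is holomorphic for small complex $\mu$ and bounded by $C|x-y|^{-n-2s}$. So $\mathcal Q_\mu$ is a bounded holomorphic family of forms on $H^s(\R^n)$, and $\mathcal Q_0$ is coercive on $\Ht(U)$. By a Neumann series, \eqref{eq: parameter} has a unique solution, which is a bounded holomorphic $H^s$-valued function of $\mu$ in a complex ball. On $B_\rho(x_0)$ we have $v_\mu=v(\cdot+\mu)$ for real $\mu$. Cauchy's estimates give $\norm{\partial^\alpha v}_{L^2(B_\rho(x_0))}\leq C^{|\alpha|+1}\alpha!$, and Sobolev embedding finishes the proof.
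\end{proof}

In particular, there is a fixed complex neighborhood $\cO_1$ of $\overline B_{2r_0}$ such that, for every bounded holomorphic $\phi$ on $\Sigma$, the function $G\phi$ is holomorphic on $\cO_1$ and
\begin{equation}\label{eq: G analytic}
 \sup_{\cO_1}|G\phi|\leq C\sup_\Sigma|\phi| .
\end{equation}

\subsection{Spherical means of the kernel}\label{sec: means}
Put $\alpha_\pm\vcentcolon=\frac12(1\pm i\cot\pi s)$, so that $\alpha_++\alpha_-=1$. The next lemma is where nonlocality enters. It says that the means of $K(\cdot,y)$ over spheres that enclose $y$ are determined by the means over spheres that do not.

\begin{lemma}\label{lem: branch}
There is $d\in(0,r_0/4)$ with the following property. Let $g$ be holomorphic with $|g|\leq1$ on $\cO_1$, and let $|y|\geq r_0$. Then the function
\[
 k_y(r)=\int_{|x|=r}K(x,y)g(x)\,dS(x),\qquad r_0-d<r<r_0,
\]
extends holomorphically to $\mathcal D\vcentcolon=\{|\zeta-r_0|<d\}\setminus[r_0,\infty)$, and
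\begin{equation}\label{eq: k bound}
 |k_y(\zeta)|\leq C\langle y\rangle^{-n-2s}\dist(\zeta,[r_0,\infty))^{-3}.
\end{equation}
Moreover, for $\chi\in C_c^\infty((r_0-d/2,r_0+d/2))$,
\begin{equation}\label{eq: branch}
 P\big(\chi(|\cdot|)g\big)(y)=\sum_\pm\alpha_\pm\langle k_y(\cdot\pm i0),\chi\rangle .
\end{equation}
\end{lemma}

\begin{proof}
We will choose a small constant $d_1$ and then take $d$ much smaller than $d_1$. If $|y|\geq r_0+d_1/2$, then $\zeta^{n-1}\int_{S^{n-1}}K(\zeta\omega,y)g(\zeta\omega)\,d\omega$ is holomorphic and $O(\langle y\rangle^{-n-2s})$ in the whole disc. In this case \eqref{eq: branch} follows from $\alpha_++\alpha_-=1$.

Now let $r_0\leq|y|\leq r_0+d_1/2$. After a rotation, $y=(0,\dots,0,|y|)$. We replace the exponent $2s$ in $K$ by a complex parameter $\sigma$ with $|\sigma|<2$. Let $k^\sigma(\tau)$ denote the resulting integral over the sphere of radius $|y|+\tau$, for real $\tau\neq0$.

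\emph{Step 1: expansion near $y$.} Use coordinates $\xi=(w,\tau)\in\R^{n-1}\times\R$ with
\[
 x(\xi)=(|y|+\tau)\big(w,\sqrt{1-w\cdot w}\big),\qquad dS=\mathcal J(\xi)\,dw .
\]
Let $Z=(x(t\xi)-y)/t=(|y|w,\tau)+O(|t||\xi|^2)$. There are constants $\delta',t_0>0$ such that, for $\xi\in\Gamma_{\delta'}$ and $t\in\CC$ with $|t||\xi|\leq t_0$, we have $Z\in\Gamma_\delta$ and $|Z|$ is comparable to $|\xi|$. On this set the function
\[
 \Phi(t,\xi)=a(x(t\xi),y,Z)\,[Z]^{-n-\sigma}g(x(t\xi))\,\mathcal J(t\xi)
\]
is holomorphic. By (K2), $\Phi(t,\lambda\xi)=|\lambda|^{-n-\sigma}\Phi(\lambda t,\xi)$ for real $\lambda\neq0$. Writing $\Phi=\sum_jt^jE_j(\xi)$, we obtain
\begin{equation}\label{eq: Ej}
 E_j(\lambda\xi)=\lambda^j|\lambda|^{-n-\sigma}E_j(\xi),\qquad|E_j(\xi)|\leq C(|\xi|/t_0)^j|\xi|^{-n-\re\sigma}.
\end{equation}
Put $b=t_0/4$ and take $d_1\leq\delta'b/2$ small. The integrand of $k^\sigma$ in these coordinates is $\Phi(1,\xi)$. Hence the cap $|w|<b$ contributes $\sum_je_j(\tau)$ to $k^\sigma(\tau)$, where
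\[
 e_j(\tau)=\int_{|w|<b}E_j(w,\tau)\,dw,\qquad0<|\tau|\leq d_1 .
\]
The rest of the sphere contributes a bounded holomorphic function of $\tau$ and $\sigma$ for $|\tau|<d_1$, $|\sigma|<2$.

\emph{Step 2: the form of the singularity.} Euler's identity for $E_j$ and the divergence theorem in $w$ give
\[
 \tau e_j'-(j-1-\sigma)e_j=\nu_j(\tau)\vcentcolon=-b\int_{|w|=b}E_j(w,\tau)\,dS(w).
\]
(If $n=1$, there is no variable $w$ and $\nu_j=0$.) By \eqref{eq: Ej}, $\nu_j=\sum_l\nu_{jl}\tau^l$ is holomorphic and $O(2^{-j})$ for $|\tau|<2d_1$. For $\sigma\notin\Z$ the same differential equation has the holomorphic solution
\[
 \tilde e_j(\tau)=\sum_l\frac{\nu_{jl}\,\tau^l}{l-j+1+\sigma},\qquad|\tilde e_j(\tau)|\leq\frac{C2^{-j}}{\dist(\sigma,\Z)}\quad\text{for }|\tau|\leq d_1 .
\]
The functions $e_j,\nu_j,\tilde e_j$ all have parity $(-1)^j$. Hence $e_j-\tilde e_j=p_j\tau^j|\tau|^{-1-\sigma}$, with \emph{the same} constant $p_j$ for both signs of $\tau$. Evaluation at $\tau=d_1$ shows that $p_j$ is holomorphic in $\sigma$ and that $|p_j|d_1^j\leq C2^{-j}/\dist(\sigma,\Z)$. Summing over $j$, we find
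\[
 k^\sigma(\tau)=p^\sigma(\tau)|\tau|^{-1-\sigma}+\tilde p^\sigma(\tau),
\]
where $p^\sigma,\tilde p^\sigma$ are holomorphic for $|\tau|<d_1$, $\sigma\notin\Z$, and bounded by $C/\dist(\sigma,\Z)$. Thus $k^\sigma|_{\tau<0}$ extends to the slit disc $\{|\tau|<d_1\}\setminus[0,\infty)$ as
\[
 \tilde k^\sigma(\tau)=p^\sigma(\tau)(-\tau)^{-1-\sigma}+\tilde p^\sigma(\tau).
\]
This has at most a simple pole at $\sigma=1$. The residue is holomorphic in $\tau$ and vanishes for $\tau<0$, where $k^\sigma(\tau)$ has no pole. So the singularity is removable. By the maximum principle in $\sigma$, the bound $|\tilde k^\sigma(\tau)|\leq C|\tau|^{-3}$ holds locally uniformly on the connected set $\mathcal S=\{|\sigma|<2\}\setminus\{-1,0\}$. Setting $k_y(\zeta)=\tilde k^{2s}(\zeta-|y|)$ gives \eqref{eq: k bound}.

\emph{Step 3: the identity.} Let $\alpha_\pm(\sigma)=\frac12(1\pm i\cot(\pi\sigma/2))$. Then
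\[
 \sum_\pm\alpha_\pm(\sigma)=1=\sum_\pm\alpha_\pm(\sigma)e^{\pm i\pi(1+\sigma)},
\]
so $k^\sigma(\tau)=\sum_\pm\alpha_\pm(\sigma)\tilde k^\sigma(\tau\pm i0)$ for both signs of $\tau$. For $-2<\sigma<-1$ all these functions are bounded. With $\phi=\chi(|\cdot|)g$ we conclude that
\[
 \int_{\R^n}\frac{a(y,y+z,z)\phi(y+z)}{|z|^{n+\sigma}}\,dz=\sum_\pm\alpha_\pm(\sigma)\langle\tilde k^\sigma(\cdot-|y|\pm i0),\chi\rangle .
\]
The right side is holomorphic on $\mathcal S$ by \eqref{eq: boundary}. To continue the left side to $\mathcal S$, symmetrize in $z$, subtract $a(y,y,z)\phi(y)$ from the numerator on $|z|<1$, and add back
\[
 -\sigma^{-1}\phi(y)\int_{S^{n-1}}a(y,y,\omega)\,d\omega .
\]
Since $\sigma^{-1}=\int_1^\infty r^{-1-\sigma}dr$ for $\sigma>0$, the value of this continuation at $\sigma=2s$ is $P\phi(y)$.
\end{proof}

\subsection{One step of propagation}\label{sec: step}
Consider functions $u$ on $\R^n$ and $F$ holomorphic on $\Sigma$ such that
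\begin{equation}\label{eq: hypothesis}
 \norm u_{C^2(\R^n)}\leq1,\qquad\sup_\Sigma|F|\leq1,\qquad|u|+|Pu-F|\leq e^{-N}\text{ in }B_{r_0}.
\end{equation}
We write $f=Pu-F$ and $c=d/16$.

\begin{lemma}\label{lem: weak}
Assume \eqref{eq: hypothesis}. There is $\chi\in C_c^\infty((r_0-8c,r_0+8c))$, with $0\leq\chi\leq1$ and $\chi=1$ on $[r_0-4c,r_0+4c]$, such that $\int\chi(|x|)fg\,dx$ is negligible, uniformly over all holomorphic $g$ with $|g|\leq1$ on $\cO_1$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff of order $m=\lceil\kappa_1N\rceil$, with $\kappa_1>0$ to be chosen. For $\zeta\in\mathcal D$ put
\[
 \Psi(\zeta)=\int_{|y|\geq r_0}k_y(\zeta)u(y)\,dy-\zeta^{n-1}\int_{S^{n-1}}(Fg)(\zeta\omega)\,d\omega .
\]
(By Vitali's theorem, $k_y(\zeta)$ is continuous in $y$.) This function is holomorphic and bounded by $C\dist(\zeta,[r_0,\infty))^{-3}$. The symmetry of $P$, together with \eqref{eq: branch} and \eqref{eq: boundary}, gives
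\[
 \int\chi(|x|)fg\,dx=\int_{B_{r_0}}u\,P(\chi(|\cdot|)g)\,dy+\sum_\pm\alpha_\pm\langle\Psi(\cdot\pm i0),\chi\rangle .
\]
The first term on the right is $O(m^2e^{-N})$.

Fix $\eta\leq d/4$ with $eC_0\eta\leq1/2$, where $C_0$ is from \eqref{eq: cutoff}. For $r\in[r_0-d/2,r_0-d/4]$,
\[
 \Psi(r)=\int_{|x|=r}\big(f-P(1_{B_{r_0}}u)\big)g\,dS
\]
is negligible. Apply \eqref{eq: two constants} in a relatively compact subdomain of $\mathcal D$. It gives $|\Psi(r\pm i\eta)|\leq Ce^{-\theta_0N}$ for $|r-r_0|\leq d/2$, with $\theta_0$ independent of $\kappa_1$. Now \eqref{eq: boundary} yields
\[
 |\langle\Psi(\cdot\pm i0),\chi\rangle|\leq Ce^{C_0\eta m-\theta_0N}+Cm2^{-m},
\]
which is negligible for $\kappa_1=\theta_0/(2C_0\eta)$.
\end{proof}

We now define the frequency filter. Let $\psi_m\in C_c^\infty(B_1)$ be an even cutoff of order $m$ that equals one on $B_{1/2}$, and define $\varphi_m$ by $\widehat{\varphi_m}(\xi)=\psi_m(\xi/(\lambda_0m))$. Integration by parts gives
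\[
 |\varphi_m(x)|\leq C(\lambda_0m)^n\min\big\{1,(C/(\lambda_0|x|))^m\big\}.
\]
We fix $\lambda_0$ so large that, for $m>n$,
\begin{equation}\label{eq: filter}
 \norm{\varphi_m}_{L^1\cap L^\infty(\R^n\setminus B_c)}\leq Cm^ne^{-m}.
\end{equation}
We also have $\sup_\Sigma|\varphi_m|\leq Cm^ne^{\lambda_0m}$. By Bernstein's inequality, the derivatives of $\varphi_m$ of order at most two are $O(m^{n+2})$ in $L^1\cap L^\infty(\R^n)$.

Let $Ce^{-\theta_1N}$ be the bound in Lemma \ref{lem: weak}. From now on we put
\[
 m=m(N)\vcentcolon=\lceil\theta_1N/(2\lambda_0)\rceil,\qquad u'\vcentcolon=\varphi_m*u .
\]

\begin{lemma}\label{lem: filter}
Suppose that $\norm u_*\leq1$, $\norm u_{C^2(B_{r_0})}\leq1$ and $|u|\leq e^{-N}$ in $B_{r_0}$. Then $u'$ is negligible in $B_{r_0-c}$ and $P(u-u')$ is negligible in $B_{r_0/2}$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq: filter}. Let $x\in B_{r_0/2}$, and let $\chi\in C_c^\infty(B_{3r_0/4})$ be a cutoff of order $k\leq m$ that equals one on $B_{5r_0/8}$. The function $\chi(u-u')$ is negligible in $L^\infty$ and moderate in $C^2$, so $P(\chi(u-u'))(x)$ is negligible.

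It remains to estimate $\int\phi\,(u-u')\,dy$, where $\phi=(1-\chi)K(x,\cdot)$. The derivatives of $\phi$ of order $k$ are bounded by $(Ck)^k$ in $L^1\cap L^2$. For $\lambda=\lambda_0m/2$ we have $\varphi_m*S_\lambda\phi=S_\lambda\phi$, and hence $\int(S_\lambda\phi)(u-u')\,dy=0$. By \eqref{eq: Jackson}, the integral is bounded by $(Ck/m)^k\norm{u-u'}_*$. This is negligible when $k$ is the integer part of a small fixed multiple of $m$.
\end{proof}

\begin{proposition}\label{prop: step}
Assume \eqref{eq: hypothesis}. Then $|u'|+|Pu'-F|$ is negligible in $B_{r_0+c}$.
\end{proposition}

\begin{proof}
Take $\chi$ from Lemma \ref{lem: weak}, and put $w=G(\chi(|\cdot|)f)$ and $v=u-w$. Since $f$ is bounded, $\norm w_{H^s}\leq C$. By the symmetry of $G$, \eqref{eq: G analytic} and Lemma \ref{lem: weak},
\[
 |\varphi_m*w(x)|=\Big|\int\chi(|y|)f(y)\,G[\varphi_m(x-\cdot)](y)\,dy\Big|\leq Cm^ne^{\lambda_0m-\theta_1N}
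\]
for all $x\in\R^n$. This is negligible by the choice of $m$. By \eqref{eq: filter}, $u'$ therefore differs from
\[
 v^\sharp\vcentcolon=(1_{B_c}\varphi_m)*v
\]
by a negligible function on $\R^n$.

We have $Pv=F$ in the shell $||x|-r_0|<4c$. By Lemma \ref{lem: regularity}, $v$ is holomorphic and bounded in a fixed complex neighborhood of the shell $||x|-r_0|\leq3c$. Hence $v^\sharp$ is holomorphic and moderate in a fixed complex neighborhood of the shell $||x|-r_0|\leq2c$. By Lemma \ref{lem: filter}, it is negligible for $r_0-2c\leq|x|\leq r_0-c$. We apply \eqref{eq: two constants} to $\zeta\mapsto v^\sharp(\zeta\omega)$ for each $\omega\in S^{n-1}$. It follows that $u'$ is negligible in $B_{r_0+2c}$.

Since $u'$ is moderate in $C^2$, the function $Pu'-F$ differs in $B_{r_0+c}$ by a negligible amount from
\[
 \int_{|y|\geq r_0+2c}K(x,y)u'(y)\,dy-F(x).
\]
This function is holomorphic and moderate in a fixed complex neighborhood of $\overline B_{r_0+c}$. It is negligible in $B_{r_0/2}$ by Lemma \ref{lem: filter} and \eqref{eq: hypothesis}. A second application of \eqref{eq: two constants} along rays completes the proof.
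\end{proof}

\subsection{Iteration over scales}

\begin{proof}[Proof of Theorem \ref{thm: UCP}]
We may assume that $W=B_{2R_0}$ with $R_0\leq1$. Constants may now depend on $K,F,u,\ell,R_0$.

\emph{Step 1: analytic approximation.} Let $\lambda=C_1N\ell(N)$, $F_N=S_\lambda F$ and $a_N=S_\lambda a$, where $S_\lambda$ acts on $a$ in the variables $(x,y)\in\R^{2n}$. If $C_1$ is large, then \eqref{eq: Jackson} with $k=N$ gives, uniformly in $z$,
\begin{equation}\label{eq: approximation}
 \norm{(a-a_N)(\cdot,\cdot,z)}_{C^2}+\norm{F-F_N}_{L^\infty}\leq Ce^{-N}.
\end{equation}
The derivatives of $a_N$ and $F_N$ of any order $k$ are bounded by $C^{k+1}k!\,\ell(N)^k$. For $k\leq N$ this follows from \eqref{eq: class}. For $k>N$ it follows from Bernstein's inequality, which gives the bound $C\lambda^k$. So $a_N$ and $F_N$ are holomorphic and uniformly bounded for $|\im x|,|\im y|<h_N$, where
\[
 h_N\vcentcolon=c_0/\ell(N)
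\]
and $c_0\leq R_0$ is a small constant. For large $N$ and every $x_0\in\R^n$, the rescaled coefficient $a_N(x_0+h_Nx,x_0+h_Ny,z)$ therefore satisfies (K2) and \eqref{eq: analytic}, with $A$ independent of $N$ and $x_0$. This fixes $r_0$, $c$ and $m(N)$. If $P_N$ is the operator with coefficient $a_N$, then the rescaled operator maps $v(x_0+h_N\cdot)$ to $h_N^{2s}(P_Nv)(x_0+h_N\cdot)$.

\emph{Step 2: the induction.} Define
\[
 u_N\vcentcolon=h_N^{-n}\varphi_{m(N)}(\cdot/h_N)*u,\qquad\epsilon_N(R)\vcentcolon=\sup_{B_R}\big(|u_N|+|Pu_N-F|\big).
\]
Since $\ell$ grows at most polynomially, $h_N^{-1}$ and $\norm{u_N}_{C^2(\R^n)}$ are moderate. We claim that there is $\theta>0$ such that for all large $N$:
\begin{enumerate}[(a)]
\item $\epsilon_N(R_0)\leq e^{-\theta N}$;
\item if $Q$ is an integer with $4\leq Q\leq N$, $R\geq R_0$ and $\epsilon_{QN}(R)\leq e^{-N}$, then $\epsilon_N(R+ch_N)\leq e^{-\theta N}$.
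\end{enumerate}
In both proofs we pass between $P$ and $P_N$ by \eqref{eq: P bound} and \eqref{eq: approximation}. The error is $e^{-N}$ times a moderate factor. Let $C_2$ be a large constant.

For (a), apply Lemma \ref{lem: filter} to $N^{-C_2}u(x_0+h_N\cdot)$ with $x_0\in B_{R_0}$. It shows that $u_N(x_0)$ and $P_N(u-u_N)(x_0)$ are negligible. Since $Pu(x_0)=F(x_0)$, (a) follows.

For (b), let $|x_0|\leq R-r_0h_N$. The functions
\[
 N^{-C_2}u_{QN}(x_0+h_N\cdot)\quad\text{and}\quad N^{-C_2}h_N^{2s}F_N(x_0+h_N\cdot)
\]
satisfy \eqref{eq: hypothesis} for the rescaled operator. As $QN\leq N^2$, the constant $C_2$ does not depend on $Q$. Because $m(QN)/h_{QN}\geq2m(N)/h_N$, the symbol of the filter with index $QN$ equals one on the support of the symbol with index $N$. Filtering $u_{QN}$ therefore gives exactly $u_N$. By Proposition \ref{prop: step}, $|u_N|+|Pu_N-F|$ is negligible in $B_{(r_0+c)h_N}(x_0)$, uniformly in $x_0,Q,R$. These balls cover $B_{R+ch_N}$, which proves (b).

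\emph{Step 3: conclusion.} Fix an integer $Q\geq\max(4,1/\theta)$. Start from (a) with index $Q^jN$ and apply (b) $j$ times. For all large $N$ and every $j$ we get
\[
 \epsilon_N\Big(R_0+cc_0\sum_{i<j}\frac1{\ell(Q^iN)}\Big)\leq e^{-\theta N}.
\]
By \eqref{eq: DC} and Cauchy's condensation test, the sum diverges as $j\to\infty$. Hence $|u_N|\leq e^{-\theta N}$ on all of $\R^n$. The Fourier transforms of $u_N$ and $u$ agree on balls whose radii tend to infinity, so $u=0$.
\end{proof}

\section{Uniqueness for quasianalytic kernels}\label{sec: uniqueness}

We repeatedly use the identity
\begin{equation}\label{eq: disjoint}
 \cB_J(v,g)=-\int_{\R^{2n}}J(x,y)g(x)v(y)\,dxdy,
\end{equation}
which holds when the supports of $v,g\in H^s(\R^n)$ are at a positive distance.

\begin{proof}[Proof of Theorem \ref{thm: uniqueness} \ref{item: kernels}]
We may assume that $W$ is a small ball with $\overline W\subset\Omega_e$. Write $\beta_j=\gamma_j^{1/2}$ and $\cB_j=\cB_{J_j}$. Let $u_j^f$ denote the solutions for $J_j$, let $P_j$ be the finite part operator of $K_j$, and let $G_j$ be the Dirichlet Green operator of $L_{J_j}$ on $L^2(\Omega)$.

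\emph{Step 1: normalization in $W$.} By \eqref{eq: disjoint}, $u_j^f=f+G_j(\beta_jP_j(\beta_jf))$ for $f\in C_c^\infty(W)$. Off the diagonal of $W\times W$, the Schwartz kernel of $\Lambda_{J_j}$ is therefore $-\beta_j(x)\beta_j(y)(K_j+R_j)(x,y)$, where
\[
 R_j(x,y)=\big\langle\beta_jK_j(x,\cdot),\,G_j[\beta_jK_j(y,\cdot)]\big\rangle_{L^2(\Omega)}
\]
is smooth on $\overline W\times\overline W$. After shrinking $W$ we have $K_j+R_j>0$. With $\eta=\beta_2/\beta_1$, the hypothesis gives
\begin{equation}\label{eq: kernels}
 K_1+R_1=\eta(x)\eta(y)(K_2+R_2)\quad\text{a.e. in }W\times W .
\end{equation}
By fixing two suitable values of $y$, we see that $\eta$ agrees a.e.\ in $W$ with a positive smooth function. Letting $y\to x$ along a fixed direction $e$ gives $s_1=s_2=\vcentcolon s$ and
\[
 \eta(x)=\big(a_1(x,x,e)/a_2(x,x,e)\big)^{1/2}.
\]
This formula extends $\eta|_W$ to a function $\tilde\eta\in\Cl(\R^n)$ with a positive lower bound. Replace $K_2$ by $\tilde\eta(x)\tilde\eta(y)K_2$ and $\beta_2$ by $\beta_2/\tilde\eta$. This does not change $J_2$. Now $\beta_1=\beta_2$ in $W$, and by \eqref{eq: kernels} the difference $S\vcentcolon=K_1-K_2$ extends smoothly to $W\times W$.

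\emph{Step 2: $S(\cdot,y)\in\Cl(\R^n)$, uniformly in $y\in\R^n$.} Write $S(x,y)=b(x,y,x-y)$ with $b=(a_1-a_2)[z]^{-n-2s}$, and put
\[
 b_i(y,z)=\sum_{|\alpha|=i}(\partial_x^\alpha b)(y,y,z)\frac{z^\alpha}{\alpha!}.
\]
Then $S(y+tz,y)\sim\sum_it^{i-n-2s}b_i(y,z)$ as $t\downarrow0$. Let $\mathcal P_i$ be the space of homogeneous polynomials of degree $i-n-2s$, understood as $\{0\}$ unless this number lies in $\N_0$. For $y\in W$, comparison with the Taylor series of $S$ shows that $b_i(y,\cdot)\in\mathcal P_i$ on $\R^n\setminus\{0\}$. Membership in a finite dimensional space of functions is equivalent to a family of linear relations, each among finitely many point values. Each relation says that a $\Cl$ function of $y$ vanishes. By quasianalyticity, $b_i(y,\cdot)\in\mathcal P_i$ for all $y\in\R^n$.

Fix $k$ and let $k'=k+n+2$. We have $S(y+z,y)=\sum_{i<k'}b_i(y,z)+\mathcal R(z,z)$, where $\mathcal R(w,z)$ is the Taylor remainder of $w\mapsto b(y+w,y,z)$. By Cauchy's estimates, the $z$-derivatives of order $k$ of these $b_i$ are bounded by $C^{k'}M_{k'}$ on the unit sphere. Since they are homogeneous polynomials, the same bound holds in the unit ball. For $|\nu|+|\nu'|\leq k$, Taylor's formula in $w$ and Cauchy's estimates in $z$ give
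\[
 |\partial_w^\nu\partial_z^{\nu'}\mathcal R(w,z)|\leq C^{k'}M_{k'}\frac{|\nu'|!}{(k'-|\nu|)!}\,|w|^{k'-|\nu|}|z|^{-n-2s-|\nu'|}.
\]
For $w=z$ and $|z|\leq1$ this is at most $C^{k'}M_{k'}|z|^{2-2s}$. Hence $S(\cdot,y)$ is $C^k$ in $B_1(y)$, and its derivatives of order $k$ are bounded by $C^{k+1}M_k$ there. For $|x-y|\geq1$ this bound follows directly from (K1).

\emph{Step 3: $K_1=K_2$.} Take balls $W',W''\subset W$ with disjoint closures. For $f\in C_c^\infty(W')$ put $v_j=\beta_ju_j^f$. These are compactly supported $L^2$ functions that vanish in $W''$. By \eqref{eq: disjoint} and the hypothesis, $P_1v_1=P_2v_2$ in $W''$. This means that
\[
 P_1(v_1-v_2)(x)=-\int S(x,y)v_2(y)\,dy\quad\text{for }x\in W''.
\]
The right side belongs to $\Cl(\R^n)$ by Step 2. Theorem \ref{thm: UCP} gives
\begin{equation}\label{eq: weighted}
 \beta_1u_1^f=\beta_2u_2^f\quad\text{for all }f\in C_c^\infty(W').
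\end{equation}
The right side then vanishes in $W''$, and hence for all $x\in\R^n$.

Fix $x\in\R^n$. By symmetry, $F\vcentcolon=S(x,\cdot)\in\Cl(\R^n)$. With $\phi=G_2(\beta_2F)$ we obtain, for all $f\in C_c^\infty(W')$,
\[
 0=\int F\beta_2u_2^f\,dy=\int F\beta_2f\,dy+\cB_2(\phi,u_2^f-f)=\int\beta_2f\,\big(F+P_2(\beta_2\phi)\big)\,dy .
\]
Thus $P_2(\beta_2\phi)=-F$ in $W'$, and $\phi=0$ by Theorem \ref{thm: UCP}. So $F$ vanishes in $W'$ and hence everywhere. We have shown that $S=0$, and we write $P=P_1=P_2$.

\emph{Step 4: $\beta_1=\beta_2$.} Let $f\in C_c^\infty(W')$. By \eqref{eq: disjoint} and \eqref{eq: weighted}, the number $\cB_j(u_j^f-f,f)$ does not depend on $j$. Since $J_1=J_2$ on $W\times W$, we get
\[
 0=\langle(\Lambda_{J_1}-\Lambda_{J_2})f,f\rangle=\cB_1(f,f)-\cB_2(f,f)=\int f^2\beta_1\,P(\beta_1-\beta_2)\,dx .
\]
By polarization, $P(\beta_1-\beta_2)=0$ in $W'$. Theorem \ref{thm: UCP} gives $\beta_1=\beta_2=\vcentcolon\beta$. Hence $J_1=J_2$ outside $\Omega\times\Omega$.

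\emph{Step 5: the interior kernel.} By \eqref{eq: weighted}, $w^f\vcentcolon=u_j^f-f$ does not depend on $j$. For $\phi\in\Ht(\Omega)$ and $f\in C_c^\infty(W')$,
\[
 \cB_j(w^f,\phi)=-\cB_j(f,\phi)=\int\beta f\,P(\beta\phi)\,dx,\qquad j=1,2 .
\]
If this vanishes for all such $f$, then $\phi=0$ by Theorem \ref{thm: UCP}. Hence the functions $w^f$ are dense in $\Ht(\Omega)$, and the same identity shows that $\cB_1=\cB_2$ on $\Ht(\Omega)$. By \eqref{eq: disjoint}, $J_1=J_2$ a.e.\ in $\Omega\times\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: uniqueness} \ref{item: potentials}]
We follow \cite{GSU20}, and we may assume that $\overline W_j\subset\Omega_e$. Let $u_j^f$ denote the solutions for $q_j$. Suppose that $h\in L^2(\Omega)$ is orthogonal to $u_j^f$ for all $f\in C_c^\infty(W_j)$, and let $\phi\in\Ht(\Omega)$ solve $(L_K+q_j)\phi=h$ in $\Omega$. Testing with $u_j^f-f$ gives $0=-\cB_K(\phi,f)=\int fP\phi\,dx$. By Theorem \ref{thm: UCP}, $\phi=0$ and so $h=0$. Hence these solutions are dense in $L^2(\Omega)$. The identity
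\[
 \langle(\Lambda_K^{q_1}-\Lambda_K^{q_2})f,g\rangle=\int_\Omega(q_1-q_2)u_1^fu_2^g\,dx
\]
now gives $q_1=q_2$.
\end{proof}

\section{Invariance of data}\label{sec: invariance}

We turn to Theorem \ref{thm: counterexample}. After a translation and a dilation we may assume that $\overline B_5\subset\Omega$. The next proposition reduces the theorem to a single property of the background.

\begin{proposition}\label{prop: invariance}
Let $K$ be a jump kernel of order $s$ such that $L_K-(-\Delta)^s$ maps $H^s(\R^n)$ into $\bigcap_kH^k(\R^n)$. Suppose that there are a ball $D\subset B_5$ and a finite dimensional space $\mathcal F\subset L^2(D)$ such that
\begin{equation}\label{eq: shield}
 u|_D\in\mathcal F\quad\text{whenever }u\in H^s(\R^n)\text{ and }L_Ku=0\text{ in }B_5 .
\end{equation}
Then $K$ has the properties \ref{item: finite}--\ref{item: families} of Theorem \ref{thm: counterexample}.
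\end{proposition}

\begin{proof}
Property \ref{item: finite} is clear. Let $\mathcal Z$ be the infinite dimensional space of real $h\in C_c^\infty(D)$ that are orthogonal to $\mathcal F$. For $h\in\mathcal Z$ let $m_h\in\Ht(B_5)$ solve $L_Km_h=h$ in $B_5$. Given $f\in H^s(\R^n)$, let $u$ solve $L_Ku=0$ in $B_5$ with $u-f\in\Ht(B_5)$. Then
\[
 \cB_K(m_h,f)=\cB_K(m_h,f-u)=\int h(f-u)\,dx=\int hf\,dx .
\]
So $L_Km_h=h$ in all of $\R^n$. It follows that $(-\Delta)^sm_h\in\bigcap_kH^k(\R^n)$, and hence $m_h\in C_c^\infty(\Omega)$. This proves \ref{item: noUCP}, and it shows that $h\mapsto m_h$ is injective.

Let $u^f$ be the solution in $\Omega$ with zero potential. The space $\mathcal N=\{f\,;\,u^f|_D=0\}$ has finite codimension in $H^s(\R^n)$. If $q$ is a potential supported in $D$ and $f\in\mathcal N$, then $qu^f=0$, and so $\Lambda_K^qf=\Lambda_Kf$. By symmetry, $\Lambda_K^q-\Lambda_K$ belongs to the space of symmetric bilinear forms on $H^s(\R^n)/\mathcal N$. This space has a finite dimension $d_0$, which does not depend on $q$.

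Next let $h$ range over a small neighborhood of zero in a subspace of $\mathcal Z$ of dimension $k+d_0$. Put $\beta=1+m_h$, $\gamma_h=\beta^2$ and $q_h=-h/\beta\in C_c^\infty(D)$. We apply the Liouville transformation of \cite{Cov20}. Writing $[\![u]\!]=u(x)-u(y)$, we have pointwise
\[
 \beta(x)\beta(y)[\![u]\!][\![v]\!]=[\![\beta u]\!][\![\beta v]\!]-[\![m_h]\!][\![\beta uv]\!].
\]
The bilinear form of the kernel $\beta(x)\beta(y)K(x,y)$ is therefore $\cB_K(\beta u,\beta v)+\int q_h\beta^2uv\,dx$. This holds first for test functions and then, by density, on $H^s(\R^n)$. Multiplication by $\beta$ is an automorphism of $\Ht(\Omega)$, and $\beta f-f\in\Ht(\Omega)$ for all $f\in H^s(\R^n)$. Hence $\Lambda_{K,\gamma_h}=\Lambda_K^{q_h}$.

Thus $h\mapsto\Lambda_{K,\gamma_h}-\Lambda_K$ is a smooth map from an open subset of $\R^{k+d_0}$ to $\R^{d_0}$. Near a point where its rank is largest, the rank is constant, and the fibers are submanifolds of dimension at least $k$. This proves \ref{item: families} for conductivities. For potentials, apply the same argument to $q=\sum_it_iq_i$ with $t_i>0$, where $q_1,\dots,q_{k+d_0}\in C_c^\infty(D)$ are nonnegative and linearly independent.
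\end{proof}

\section{Construction of counterexamples}\label{sec: counterexamples}

An $s$-harmonic function in $B_5$ is given in $B_2$ by an average of its values outside $B_3$, and this averaging operator is very close to one of finite rank. We cancel the small remainder on a ball $D$ by changing the rates of the jumps between $B_2$ and $\R^n\setminus B_3$. The kernel has to stay symmetric, so the correction acts back on the solution. A quadratic operator equation accounts for this feedback. The failure of \eqref{eq: DC} is used only to obtain compactly supported functions in $\Cl$.

\begin{proof}[Proof of Theorem \ref{thm: counterexample}]
Write $L_0=(-\Delta)^s$.

\emph{Step 1: a smooth mean value formula.} The Poisson kernel of $L_0$ in $B_r$ is
\[
 \mathsf P_r(x,y)=c_{n,s}\Big(\frac{r^2-|x|^2}{|y|^2-r^2}\Big)^s|x-y|^{-n},\qquad|x|<r<|y|,
\]
and it has integral one in $y$. The Green operator $\mathsf G_r$ is bounded on $L^\infty$, uniformly for $3\leq r\leq4$. If $u\in H^s(\R^n)$ is smooth near $\overline B_r$, then $u=\int_{|y|>r}\mathsf P_r(\cdot,y)u(y)\,dy+\mathsf G_rL_0u$ in $B_r$. For these facts see \cite{Rie38,Buc16}. Choose $0\leq\omega\in\Cl\cap C_c^\infty((3,4))$ with integral one, and put
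\[
 \mathsf E=\int\omega(r)\mathsf G_r\,dr,\qquad\mu_y(x)=\int_0^{|y|}\omega(r)\mathsf P_r(x,y)\,dr,\qquad\mathsf Mu=\int\mu_y\,u(y)\,dy .
\]
Then $\mathsf M1=1$, $\mu_y=0$ for $|y|\leq3$, and
\begin{equation}\label{eq: mean value}
 u=\mathsf Mu+\mathsf EL_0u\quad\text{in }B_3
\end{equation}
for every $u\in H^s(\R^n)$ that is smooth in $B_5$.

If $f\in L^\infty(\R^n)$ vanishes in $B_\rho$, where $\rho\leq3$, then $\mathsf Ef$ is bounded and $s$-harmonic in $B_\rho$. By the Poisson formula, each compact subset of $B_\rho$ has a complex neighborhood, independent of $f$, in which $\mathsf Ef$ is holomorphic and bounded by $C\norm f_{L^\infty}$.

Let $\cO\subset\CC^n$ be the set of points within a small distance of $\overline B_2$. Let $\cH$ be the real Hilbert space of square integrable holomorphic functions on $\cO$ that are real at real points. We claim that
\begin{equation}\label{eq: mu}
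 \big\lVert\partial_y^\alpha\big(\langle y\rangle^{n+2s}\mu_y\big)\big\rVert_{\cH}\leq C^{|\alpha|+1}M_{|\alpha|}\quad\text{for all }y\text{ and }\alpha .
\end{equation}
For $|y|\geq5$, the function $\langle y\rangle^{n+2s}\mu_y(x)$ is holomorphic and bounded in a complex neighborhood of fixed width, so \eqref{eq: mu} holds there. For $3\leq|y|\leq5$ we substitute $r=t|y|$ and get
\[
 \mu_y(x)=c_{n,s}[x-y]^{-n}|y|^{1-2s}\int_0^1\omega_x(t|y|)(1-t^2)^{-s}\,dt,
\]
where $\omega_x(r)=\omega(r)(r^2-x\cdot x)^s$ belongs to $\Cl(\R)$, uniformly for $x\in\cO$. This proves \eqref{eq: mu}. In particular, $\mathsf M$ maps $L^2+L^\infty$ into $\cH$. For $p\in\cH$, the function $\mathsf M^*p(y)=\langle\mu_y,p\rangle_{\cH}$ is bounded and vanishes in $B_3$. Hence $\mathsf C\vcentcolon=\mathsf E\mathsf M^*$ is a bounded operator on $\cH$.

\emph{Step 2: a right inverse of $\mathsf E$ on a small ball.} Let $\cO_0\Subset\cO$ be a thinner neighborhood of $\overline B_{1/2}$ of the same kind. Let $\cH_0$ be the space of bounded holomorphic functions on $\cO_0$ that are real at real points. For $0<t<1/4$ take $\chi_1,\chi_2\in\Cl$ with values in $[0,1]$ such that
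\[
 \chi_1\in C_c^\infty(B_2),\quad\chi_1=1\text{ on }B_1,\qquad\chi_2\in C_c^\infty(B_{2t}),\quad\chi_2=1\text{ on }D\vcentcolon=B_t .
\]
For $g\in\cH_0$ define
\[
 \mathsf J_0g=\chi_1L_0(\chi_2g),\qquad\mathsf Rg=\mathsf E\big((1-\chi_1)L_0(\chi_2g)\big).
\]
The function $(1-\chi_1)L_0(\chi_2g)$ vanishes in $B_1$ and is bounded by $Ct^n\norm g_{\cH_0}$. We fix $t$ so small that $\mathsf R$ has norm at most $1/2$ on $\cH_0$. Applying \eqref{eq: mean value} to $\chi_2g$ gives $\mathsf E\mathsf J_0g=g-\mathsf Rg$ in $D$.

Let $\mathcal G$ be the Banach space of real functions supported in $\overline B_2$ for which the norm $\sup_\alpha H_1^{-|\alpha|}M_{|\alpha|}^{-1}\norm{\partial^\alpha f}_{L^\infty}$ is finite. The operator $L_0$ commutes with derivatives and is bounded from $C^2(\R^n)$ to $L^\infty(\R^n)$. So $\mathsf J_0\colon\cH_0\to\mathcal G$ is bounded if $H_1$ is large. By Montel's theorem, the operator
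\[
 \mathsf J\colon\cH\to\mathcal G,\qquad\mathsf Jg=\mathsf J_0(I-\mathsf R)^{-1}(g|_{\cO_0}),
\]
is compact. It satisfies
\begin{equation}\label{eq: right inverse}
 \mathsf E\mathsf Jg=g\quad\text{in }D .
\end{equation}

\emph{Step 3: the kernel.} Let $\epsilon'\in(0,1)$ be small. By compactness, there is an orthogonal projection $\Pi$ of finite rank in $\cH$ such that $\mathsf N\vcentcolon=\mathsf J(I-\Pi)$ has norm at most $\epsilon'$ from $\cH$ to $\mathcal G$. This bound persists if we enlarge the range of $\Pi$. We may therefore assume that the range contains the constant $1$ and the vector representing the functional $g\mapsto\int\mathsf Jg\,dx$. If $\mathsf N^*\colon L^2(B_2)\to\cH$ denotes the adjoint, then
\begin{equation}\label{eq: constants}
 \mathsf N1=0,\qquad\mathsf N^*1=0 .
\end{equation}
Define $\mathsf Q\colon\cH\to L^2(B_2)$ by $\mathsf Qp=(p-\mathsf E\mathsf Np)|_{B_2}$. Its norm is bounded independently of $\epsilon'$. For small $\epsilon'$, the map $\mathsf B\mapsto I-\mathsf C\mathsf B^*\mathsf N^*\mathsf Q\mathsf B$ is thus a contraction on the set of operators on $\cH$ with $\norm{\mathsf B-I}\leq1$. Its fixed point satisfies
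\begin{equation}\label{eq: Riccati}
 (I+\mathsf C\mathsf B^*\mathsf N^*\mathsf Q)\,\mathsf B=I .
\end{equation}
The first factor is invertible, and it fixes the constant $1$ by \eqref{eq: constants}. Hence $\mathsf B1=1$.

Let $T=\mathsf N\mathsf B\mathsf M$. Its kernel $T(x,y)=(\mathsf N\mathsf B\mu_y)(x)$ is supported in $\overline B_2\times(\R^n\setminus B_3)$. We set
\[
 K(x,y)\vcentcolon=K_0(x,y)-T(x,y)-T(y,x).
\]
This kernel is symmetric. It equals $K_0$ for $|x-y|<1$ and on $\Omega_e\times\Omega_e$. By \eqref{eq: mu},
\[
 \big|\partial_x^\alpha\partial_y^{\alpha'}\big(\langle y\rangle^{n+2s}T(x,y)\big)\big|\leq\epsilon'C^{|\alpha|+|\alpha'|+1}M_{|\alpha|+|\alpha'|},
\]
with $C$ independent of $\epsilon'$. The function $(|x-y|/\langle y\rangle)^{n+2s}$ is holomorphic and bounded in a complex neighborhood of fixed width of the support of $T$. Therefore \eqref{eq: small} holds if $\epsilon'$ is a small multiple of $\epsilon$. In particular, $K\in\Kl^s$ for small $\epsilon$.

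By \eqref{eq: constants}, $T1=0$ and $T^*1=\mathsf M^*\mathsf B^*\mathsf N^*1=0$. Consequently
\[
 L_K=L_0+T+T^*,
\]
and $T+T^*$ maps $L^2(\R^n)$ into $\bigcap_kH^k(\R^n)$.

\emph{Step 4: the solutions.} Let $u\in H^s(\R^n)$ solve $L_Ku=0$ in $B_5$. Then $L_0u=-(T+T^*)u$ is smooth in $B_5$, and so is $u$. Put $p=\mathsf B\mathsf Mu$. Formula \eqref{eq: mean value} gives
\[
 u=\mathsf Mu-\mathsf E\mathsf Np-\mathsf C\mathsf B^*\mathsf N^*u\quad\text{in }B_2 .
\]
By \eqref{eq: Riccati}, $\mathsf Mu=p+\mathsf C\mathsf B^*\mathsf N^*\mathsf Qp$. Substituting this, we find
\[
 u-\mathsf Qp=-\mathsf C\mathsf B^*\mathsf N^*(u-\mathsf Qp)\quad\text{in }B_2 .
\]
The operator on the right has norm $O(\epsilon')$ on $L^2(B_2)$, so $u=\mathsf Qp$ in $B_2$. By \eqref{eq: right inverse},
\[
 u=p-\mathsf E\mathsf J(I-\Pi)p=\Pi p\quad\text{in }D .
\]
Hence \eqref{eq: shield} holds with $\mathcal F=(\Pi\cH)|_D$, and Proposition \ref{prop: invariance} completes the proof.
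\end{proof}

\end{document}
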